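\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Strichartz inequalities for convex dispersion]{The Strichartz inequality and its refinement for arbitrary convex dispersion in dimensions two, three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Strichartz inequality with the Kenig--Ponce--Vega weight for the equation $iu_t+\phi(D)u=0$ on $\R\times\R^d$, $2\le d\le4$, where $\phi$ is an arbitrary convex function. The constant is absolute. Equivalently, the endpoint Stein--Tomas theorem with affine surface measure holds for every convex hypersurface in $\R^3$, $\R^4$ and $\R^5$. We also obtain scale invariant estimates beyond the Stein--Tomas exponent and, as an application, a uniform refined Strichartz inequality.
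\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Strichartz inequality}
Let $\phi$ be a convex function on an open convex set $U\subset\R^d$, and consider
\[
iu_t+\phi(D)u=0,\qquad u(0)=u_0\in L^2(\R^d),\qquad \operatorname{supp}\widehat{u_0}\subset U .
\]
The Hessian $D^2\phi$ exists almost everywhere. The natural Strichartz inequality for this equation is
\begin{equation}\label{eq:str}
\big\|(\det D^2\phi)^{\frac1{2(d+2)}}(D)\,e^{it\phi(D)}u_0\big\|_{L^q(\R\times\R^d)}\le C\|u_0\|_{L^2},\qquad q=2+\frac4d .
\end{equation}
For $d=1$ it is due to Sj\"olin \cite{Sj}; see also Kenig, Ponce and Vega \cite{KPV}. Jiang, Pausader and Shao \cite{JPS} refined it for $\phi(\xi)=\xi^4+a\xi^2$, $a\ge0$, and deduced a linear profile decomposition. Jiang, Shao and Stovall \cite{JSS} treated these symbols in higher dimensions.

Carbery and Ziesler \cite{CZ} studied the question whether \eqref{eq:str} holds for $d\ge2$ and all convex $\phi$, with a constant depending only on $d$. They showed that the damped dispersive estimate on which the usual proof rests is false in this generality. Positive results are known for surfaces of revolution \cite{CKZ,Sh}, for smooth surfaces in $\R^3$ with an arbitrarily small loss \cite{Li}, and, under multiplicity hypotheses, in part of the Stein--Tomas range \cite{O1,O2}.

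We answer the question for $d\le4$. Identify $U$ with the graph of $\phi$ and put
\[
d\mu=(\det D^2\phi)^{\frac1{d+2}}d\xi,\qquad \E f(t,x)=\int e^{i(x\cdot\xi+t\phi(\xi))}f(\xi)\,d\mu(\xi).
\]

\begin{theorem}\label{thm:main}
Let $d\in\{2,3,4\}$. There is $p_*>2$ such that for $1\le p<p_*$, $s=\frac{d+2}{d}p'$ and every convex $\phi$,
\[
\|\E f\|_{L^s(\R^{d+1})}\le C_{d,p}\|f\|_{L^p(\mu)} .
\]
In particular \eqref{eq:str} holds with an absolute constant.
\end{theorem}

\begin{remark}[Generality]
No smoothness, finite type or doubling condition is imposed. For instance, the single condition $\det D^2\phi\ge1$ almost everywhere implies the Strichartz inequality without weight. A closed convex hypersurface is a finite union of graphs, so it is covered as well.
\end{remark}

\begin{remark}[The range of dimensions]\label{re:dim}
We expect the theorem to hold for every $d$, but we do not prove this. The argument needs a decoupling inequality for convex bodies in $\R^d$ at some exponent larger than $2+4/d$. Theorem \ref{thm:dec} reaches the exponents $6$, $15/4$ and $70/23$ for $d=2,3,4$, which suffice. For $d=5$ it reaches $315/116<14/5$. This is the only obstruction to treating $d\geq 5$.
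\end{remark}

\begin{remark}[Rounded polytopes]
A polytope with slightly rounded vertices carries all of its affine surface measure near the vertices. These may lie at arbitrarily many scales. So the problem contains an exponential sum estimate for points in convex position, and any loss depending on their diameter is fatal. Section \ref{sec:gaps} deals with this.
\end{remark}

\subsection{An application}
The following is the analogue, for all convex symbols at once, of the refinement \cite[Lemma 1.1]{JPS} from which the profile decomposition starts.

\begin{theorem}\label{thm:refined}
Let $d\in\{2,3,4\}$. There are $c,C>0$ such that for every convex $\phi$,
\[
\|\E f\|_{L^q}\le C\Big(\sup_\theta|\theta|^{-1/q}\int_\theta|f|\,d\mu\Big)^{c}\|f\|_{L^2(\mu)}^{1-c},
\]
where $\theta$ ranges over the parallelepipeds in $\R^{d+1}$.
\end{theorem}

Both theorems come from one statement, Proposition \ref{prop:key}: if $\E f$ is nearly as large as possible on a set, then a definite part of that set lies in one ellipsoid of the same volume.

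Several known ideas enter the proof. We use the broad--narrow decomposition of Bourgain and Guth \cite{BG,BD}, Guth's proof \cite{Gu} of the multilinear estimate of \cite{BCT}, and Macbeath regions as in \cite{BL}. The pruning and the high--low argument come from Guth, Maldague and Wang \cite{GMW}. Roy \cite{Roy} used them to prove uniform decoupling for convex plane curves, which is the closest predecessor of Theorem \ref{thm:dec}. Lemma \ref{le:tree}(a) is a form of refined decoupling \cite{GIOW}. Sparse families of balls come from Tao \cite{Tao}, and Lemma \ref{le:ramsey} comes from metric Ramsey theory \cite{BLMN,MN}. Diameter-free bounds on convex curves were obtained by a different method in \cite{CDW}.

Section \ref{sec:not} fixes the notation. Section \ref{sec:dec} proves the decoupling inequality, and Section \ref{sec:gaps} removes its dependence on the diameter. Section \ref{sec:loc} treats surfaces of polynomial size. Theorems \ref{thm:main} and \ref{thm:refined} are proved in Sections \ref{sec:main} and \ref{sec:ref}.

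\section{Notations}\label{sec:not}

We put $n=d+1$, $q=\frac{2(n+1)}{n-1}$ and $q_0=\frac{2n}{n-1}$. Exponents written $C$ or $c$ depend only on $n$. Implicit constants may also depend on fixed auxiliary parameters such as $\eps,J,k$, but never on the convex set. The \emph{spectrum} of a function is the support of its Fourier transform.

Fix $L=100n^2$. For a symmetric convex body $M$ let $|y|_M=\sup_{v\in M}v\cdot y$, and let $M^\circ$ be the unit ball of this norm. Let $\varphi_M$ be the probability density proportional to $(1+|y|_M)^{-L}$. A function $w\ge0$ is \emph{tame for $M$} if $w(x+y)\le(1+|y|_M)^Lw(x)$. We write $P_r$ for convolution with a probability density that is comparable to $\varphi_{B(0,1/r)}$ and has spectrum in $B(0,1/2r)$.

If $v$ has spectrum in a translate of $CM$, then $|v|\lesssim|v|*\varphi_M$. The function $v^*(x)=\sup_y|v(x+y)|(1+|y|_M)^{-L}$ is tame, and Peetre's inequality gives
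\begin{equation}\label{eq:peetre}
v^*(x)^t\lesssim|M|\int|v(x+y)|^t(1+|y|_M)^{-Lt}dy,\qquad t\ge1/n .
\end{equation}
So integrals of products of functions $v^*$ are controlled by those of products of translates of the functions $v$.

\subsection{Cells}
Let $K$ be a bounded open convex set and $\xi\in K$. Put $M(\xi)=(K-\xi)\cap(\xi-K)$. By convexity,
\begin{equation}\label{eq:slow}
(1-a)M(\xi)\subset M(\eta)\subset(1+a)M(\xi)\qquad\text{if }\eta\in\xi+aM(\xi),\ a<1 .
\end{equation}
We call $\xi+aM(\xi)$ an \emph{$a$-cell}. A finite family of points has \emph{multiplicity $m$} if every $\frac12$-cell contains at most $m$ of them. Its $a$-cells then overlap $O_a(m)$ times. Moreover:
\begin{itemize}
\item[(P)] if $X$ is a subfamily and $X-X\subset AM(\xi)$ for all $\xi\in X$, where $A\ge1$, then $\#X\lesssim mA^n$.
\end{itemize}
A \emph{net} of a set is a maximal subset whose $a$-cells are disjoint, for a small fixed $a$. It has multiplicity $O_a(1)$, and its $4a$-cells cover the set.

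\begin{lemma}\label{le:expose}
For each $\xi\in K$ there is an affine function $\ell_\xi\ge0$ on $K$ with $\ell_\xi(\xi)=1$ and $K\cap\{\ell_\xi\le A\}\subset\xi+2n^2AM(\xi)$ for $A\ge1$. In a family of bounded multiplicity with all $|M(\xi)|$ comparable, $O(A^n)$ members satisfy $\ell_\xi\le A$.
\end{lemma}

\begin{proof}
Choose $y_1,\dots,y_n$ in the polar of $K-\xi$ with maximal $|\det|$, and let $\ell_\xi(\eta)=1-\frac1n\sum y_i\cdot(\eta-\xi)$. If $\eta\in K$ and $\ell_\xi(\eta)\le A$, then $|y_i\cdot(\eta-\xi)|\le nA$. Every $y$ in the polar has coordinates at most $1$ in this basis, which gives the inclusion. Also $\ell_\xi\le2A$ on $\eta+M(\eta)$, so the count follows by comparing volumes.
\end{proof}

\subsection{The affine measure}
In Sections \ref{sec:gaps}--\ref{sec:main}, $K$ is the epigraph of a smooth function with positive definite Hessian, or an affine image of one. Let $\nu$ be the outer unit normal, $\kappa$ the Gauss curvature, and $\omega=\kappa^{-1/(n+1)}\nu$. Then
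\[
d\mu=|\omega|^{-1}dS=|\omega|^nd\nu .
\]
A linear map of determinant one preserves $\mu$ and acts on $\omega$ as it acts on physical space. A dilation by $t$ multiplies $\mu$ by $t^{2n/q}$. We write $u=\E f$, $f_G=f1_G$, $u_G=\E f_G$ and $\|f\|=\|f\|_{L^2(\mu)}$. For symmetric convex sets $B$ and convex sets $\theta$,
\begin{equation}\label{eq:cone}
\mu\{\omega\in B\}\le n|B|,\qquad \mu(\theta)\lesssim|\theta|^{2/q}.
\end{equation}
The first bound is integration in polar coordinates. The second is H\"older's inequality after $\theta$ is normalized.

Since $\partial K$ is a union of $2n$ Lipschitz graphs, Plancherel's theorem gives
\begin{equation}\label{eq:trace}
r^dP_r|u|^2\lesssim\int|f|^2|\omega|^{-1}d\mu .
\end{equation}
Hence for a centered ellipsoid $B$ of volume one,
\begin{equation}\label{eq:box}
\|u\|_{L^2(x+B)}\lesssim\Gamma^{-1/2}\|f\|\qquad\text{if }\omega\notin\Gamma B\text{ on }\operatorname{supp}f .
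\end{equation}
We also use local orthogonality: $P_r|u|^2\lesssim\sum_\theta(\int_\theta|f|\,d\mu)^2$, the sum running over a grid of cubes of side $1/r$.

\begin{lemma}\label{le:cover}
Let $r_{i+1}\ge10r_i$ for $0\le i<k$. Any $N$ points in a metric space are covered by $O(kN^{1/k}\log 2N)$ collections of balls. Each collection consists, for some $i<k$, of balls of radius $2r_i$ whose centers are $r_{i+1}/2$-separated.
\end{lemma}

\begin{proof}
Each point $x$ has an index $i$ with $\#B(x,r_{i+1})\le N^{1/k}\#B(x,r_i)$. Sort the points by $i$ and by the dyadic size of $\#B(x,r_i)$. In each class take a maximal $2r_i$-separated subset. Each of its points is within $r_{i+1}/2$ of at most $2N^{1/k}$ others, so a greedy coloring finishes the proof.
\end{proof}

\section{A decoupling inequality for convex bodies}\label{sec:dec}

In this section $n\ge1$ is arbitrary. Let $\Dec_{n,p}(R)$ be the best constant in
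\[
\Big\|\sum v_\xi\Big\|_p\le\Dec_{n,p}(R)\Big(\sum\|v_\xi\|_p^2\Big)^{1/2}.
\]
Here $K\subset\R^n$ has diameter at most $1$, the points $\xi$ have multiplicity one and distance at least $1/R$ from $\partial K$, and $v_\xi$ has spectrum in the $\frac12$-cell at $\xi$.

Multiplicity $m$ costs a factor $O(m^{1/2})$. Passing to $a$-cells costs a constant, by a smooth partition of unity. The inequality extends to cylinders by Minkowski's inequality. Let $\beta_n(p)\le n$ be the infimum of the $\beta$ with $\Dec_{n,p}(R)\lesssim R^\beta$.

\begin{theorem}\label{thm:dec}
Put $p_1=\infty$ and $p_n=(q_0+2)/(1+2/p_{n-1})$. Then $\beta_n(p)=0$ for $2\le p\le p_n$.
\end{theorem}

Thus $p_2=6$, $p_3=15/4$, $p_4=70/23$ and $p_5=315/116$. For $n=3,4,5$,
\begin{equation}\label{eq:exps}
q_0<p_n<q<p_{n-1},\qquad q\le4 .
\end{equation}

Let $Q$ be large. We call $n$ spherical caps of diameter $Q^{-3n}$ \emph{transversal} if their centers $e_i$ satisfy $|\det(e_1,\dots,e_n)|\ge Q^{-n}$. If a set of such caps contains no transversal tuple, then the centers lie within $1/Q$ of a hyperplane.

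\begin{lemma}\label{le:LW}
Let $e_i$ be as above and $r\ge1$. Let $\rho_i\ge0$ have spectrum in $\{|k|\lesssim1,\ |k\cdot e_i|\lesssim Q^{-3n}|k|+1/r\}$. Then
\[
r^{-n}\int_{B(x,r)}\prod\rho_i^{1/d}\lesssim Q^Cr^{C/\log Q}\prod\big(P_r\rho_i(x)\big)^{1/d}.
\]
\end{lemma}

\begin{proof}
At the cost of $Q^C$, take the $e_i$ to be the standard basis, with $Q^{-1}$ in place of $Q^{-3n}$. Let $s\le t\le\min(Qs,r)$. The spectrum of $P_s\rho_i$ lies in $\{|k_i|\lesssim1/t\}$, so $P_s\rho_i$ is dominated by its average along $e_i$ at scale $t$. On a cube of side $t$, the Loomis--Whitney inequality gives $\int\prod(P_s\rho_i)^{1/d}\lesssim\int\prod(P_t\rho_i)^{1/d}$. Iterate, starting from $\rho_i\lesssim P_1\rho_i$.
\end{proof}

\subsection{Trees}
Let $K$ have diameter $O(1)$ and let $R=Q^J$. Put $K_k=K+B(0,Q^{-k})$ and let $M_k$ be the regions of $K_k$. At points of $\overline K$,
\begin{equation}\label{eq:nest}
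M_{k+1}\subset M_k\subset QM_{k+1},\qquad B(0,Q^{-k})\subset M_k .
\end{equation}
An \emph{atom} is a function with a position $\xi\in\overline K$ and a unit normal $\nu$. We require that its spectrum lie in $\xi+\frac12M_J(\xi)$ and that $\nu\cdot(\eta-\xi)\lesssim1/R$ for $\eta\in K$.

Let $v$ be a sum or integral of atoms. Take a net of the positions in $K_J$, then a net of this net in $K_{J-1}$, and so on. Attach each point to a net point whose cell contains it. This gives a tree. A node $\tau$ of level $k$ has a center $\xi_\tau$, a region $M_\tau=M_k(\xi_\tau)$, and a function $v_\tau$, the sum of its atoms. If the nets are fine enough in terms of $J$, then by \eqref{eq:slow} the cells containing the spectra grow as little as we wish.

The \emph{frame} of $\tau$ is a linear coordinate system in which $M_\tau$ is comparable to the unit ball. In this frame the children of $\tau$ form a family of bounded multiplicity in
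\[
K_\tau=K_{k+1}\cap(\xi_\tau+2M_\tau),
\]
with unchanged regions, at distance $\gtrsim1/Q$ from the boundary. There are $O(Q^n)$ children.

Split each child $v_{\tau'}$ into parts $v_{\tau',e}$ according to the cap $e$ containing the normal, measured in the frame of $\tau$. Put
\[
\Br_\tau=\sum\prod_{i=1}^n(v^*_{\tau_i,e_i})^{1/n},
\]
where $*$ refers to $M_\tau$ and the sum runs over the $Q^{O(1)}$ tuples with transversal caps.

\begin{lemma}\label{le:tree}
Let $w_\tau$ be tame for $M_\tau$ and positive at the leaves. Put $W=\sum_\tau w_\tau$ and $I=\sum_{\rm leaves}\int|v_\tau|^pw_\tau^{1-p/2}$. Then, for $2\le p<\infty$ and $\eps>0$:
\begin{itemize}
\item[(a)] $\int|v|^pW^{1-p/2}\lesssim Q^CR^{p\beta_n(p)+\eps}I$;
\item[(b)] if $\beta_{n-1}(p)=0$, then $\int|v|^pW^{1-p/2}\lesssim Q^CR^\eps\big(I+\sum_\tau\int\Br_\tau^pw_\tau^{1-p/2}\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
Replace each $w_\tau$ by its least majorant that is tame for $Q^{-1}M_\tau$. This costs $Q^C$, once. Let $W_\tau$ be the sum of the weights of $\tau$ and its descendants.

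Work in the frame of $\tau$, on a ball $B$ of radius $Q$ with center $x$. Let $\psi$ be a Schwartz function adapted to $B$, with spectrum in $B(0,c/Q)$ and $|\psi|\ge1$ on $B$. Then
\[
\|v_\tau\|_{L^p(B)}\lesssim\Dec_{n,p}(CQ)\Big(\sum_{\tau'}\|\psi v_{\tau'}\|_p^2\Big)^{1/2}.
\]
By H\"older's inequality,
\[
\Big(\sum\|\psi v_{\tau'}\|_p^2\Big)^{p/2}\le W_\tau(x)^{p/2-1}\sum\|\psi v_{\tau'}\|_p^pW_{\tau'}(x)^{1-p/2}.
\]
Summing over $B$ and iterating proves (a).

For (b) it suffices to replace $\Dec_{n,p}(CQ)$ by $Q^\eps$, with an error $Q^C\|\Br_\tau\|_{L^p(B)}$. Call $\tau'$ significant if $\sup_B|v_{\tau',e}|>(2Q)^L\Br_\tau(x)$ for some $e$. The other children go into the error. The caps $e$ of the significant children contain no transversal tuple. So there is a unit vector $h$ such that each significant center $\xi$ has a unit vector $\nu\perp h$ with $\nu\cdot(\eta-\xi)\lesssim1/Q$ on $K_\tau$.

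Project along $h$ and group these centers by a net in the projection of $K_\tau$. The hypothesis decouples the groups. Within one group, all the sets $\xi+M(\xi)$ lie in a slab of width $O(1/Q)$ with normal $\nu_0$. Let $K'$ be the part of $K_\tau$ in this slab, and let $\pi$ be the projection along $\nu_0$.

If $\pi\xi\pm y\in\pi K'$, then $\xi\pm y+t_\pm\nu_0\in K_\tau$ with $|t_\pm|\lesssim1/Q$. Since $B(\xi,c/Q)\subset K_\tau$, convexity gives $cy\in M(\xi)$. So $M(\xi)$ is comparable to $M_{\pi K'}(\pi\xi)\times[-1/Q,1/Q]$. By (P), the points $\pi\xi$ have bounded multiplicity in $\pi K'$. A second use of the hypothesis decouples the group.
\end{proof}

Taking the weights to be suitable constants in (b) gives
\begin{equation}\label{eq:BG}
\|v\|_p^2\lesssim Q^CR^\eps\Big(\sum_{\rm leaves}\|v_\tau\|_p^2+\sum_\tau\|\Br_\tau\|_p^2\Big).
\end{equation}

\subsection{Proof of Theorem \ref{thm:dec}}
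For $n=1$ a family has $O(\log R)$ members. Let $n\ge2$. By interpolation with $p=2$ we may take $p=p_n\le p_{n-1}$. Suppose that $\beta=\beta_n(p)>0$.

We may assume that all points are at distance comparable to $1/R$ from the boundary and that the spectra lie in $\frac14$-cells. The functions are then atoms, the normal pointing to the nearest boundary point. In the frame of a node of level $k$ they are atoms of bounded multiplicity at scale $R/Q^k$. By \eqref{eq:BG} and \eqref{eq:peetre}, with $J$ large, the following claim gives a contradiction.

\emph{Claim.} There is $\beta'<\beta$ with this property. Let $v^1,\dots,v^n$ be sums of such atoms with $\sum\|v_\xi\|_p^2\le1$ and with normals in transversal caps. Then $\|\prod|v^i|^{1/n}\|_p\lesssim Q^CR^{\beta'}$.

After localizing to a ball of radius $R$, it suffices to bound $\prod\lambda_i^{1/n}|\Omega|^{1/p}$, where $|v^i|\ge\lambda_i\ge R^{-C}$ on $\Omega$. We know that $\lambda_i|\Omega|^{1/p}\lesssim R^{\beta+\eps}$ for every $i$, so we need a power gain for one $i$.

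Build a tree for each $v^i$ with ratio $T=R^{1/I}$, where $I$ is large. Stop at the level $j$ for which $r=T^j$ is closest to $R^{\beta/2n}$. In this proof $\lessapprox$ hides factors $(QT)^CR^\eps$. Let $\varpi_\tau$ be the convolution of the kernel of $P_r$ with the kernels $\varphi_{M_{\tau'}}$, where $\tau'$ runs over $\tau$ and its ancestors of level at least $j$.

\textbf{Step 1: pruning.} Fix $i$. For $k=I,I-1,\dots,j$, let $u_\tau$ be the sum of the already pruned functions of the children of $\tau$; at level $I$ it is the sum of the atoms. We replace $u_\tau$ by a function $v_\tau$ with $|v_\tau|\le|u_\tau|$. Each operation below splits $\sum u_\tau$ into $(\log R)^{O(1)}$ parts and a uniformly negligible error. We keep one part and shrink $\Omega$ by a logarithmic factor, so that the sum stays $\gtrapprox\lambda_i$ on $\Omega$.

Let $\psi_P\ge0$ be a Schwartz partition of unity adapted to translates $P$ of $M_\tau^\circ$, with spectrum in a small multiple of $M_\tau$. All spectra then remain in $\frac12$-cells.

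(i) Sort the $P$ by the size $a$ of $\|\psi_P^{1/2}u_\tau\|_\infty$, and the nodes by the total volume $V$ of the $P$ kept. The result $u'_\tau=u_\tau\sum\psi_P$ satisfies $\|u'_\tau\|_s\lesssim aV^{1/s}$ for $s\ge2$. Also $aV^{1/p}\lesssim\|u_\tau\|_p$.

(ii) Put $\rho_\tau=|u'_\tau|^2*\varpi_\tau$, which is tame for $M_\tau$. Sort the $P$ by the size $\sigma\lesssim a^2$ of $\rho_\tau$ at their centers, and let $v_\tau=u'_\tau\sum\psi_P$. By tameness, $|v_\tau|\lesssim|u'_\tau|\min(\rho_\tau/\sigma,\sigma/\rho_\tau)$.

The kernel $\varpi_\tau$ is essentially constant on translates of $Y=M_\tau^\circ+B(0,r)$ and is $\gtrsim1/|Y|$ on $Y$. So $|u'_\tau|^2/\rho_\tau$ has bounded averages on these translates, and
\begin{equation}\label{eq:sigma}
|v_\tau|^2*\varpi_\tau\lesssim\min(\rho_\tau,\sigma).
\end{equation}

(iii) Sort the nodes by $|M_\tau|$. By Lemma \ref{le:expose} and a coloring, we can arrange that $\ell_\tau(\xi_{\tau'})\ge10$ whenever $\tau\ne\tau'$.

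(iv) Call a set of nodes a \emph{slice} if its projection along some vector has multiplicity at most $T^{3n}$. Repeatedly remove a largest slice, and sort the removed slices by size. The $N$ nodes that we keep form $b$ slices of size about $N/b$, and contain no slice of size larger than $2N/b$.

\textbf{Step 2: estimates at level $k$.} Decoupling one level at a time gives
\begin{equation}\label{eq:Z}
Z:=N^{1/2}aV^{1/p}\lessapprox(R/T^k)^\beta .
\end{equation}
Put $t=\lambda_i/(N^{1/2}a)$ and $z=|\Omega|/V$. Decoupling each slice by the induction hypothesis gives
\begin{equation}\label{eq:slices}
t\,z^{1/p_{n-1}}\lessapprox b^{1/2}.
\end{equation}

Put $A_k=\sum_\tau\min(\rho_\tau,\sigma)$. Put $H_k=\sum(v_\tau\overline{v_{\tau'}})*\varpi_\pi$, where the sum is over distinct siblings $\tau,\tau'$ with parent $\pi$. By \eqref{eq:sigma},
\begin{equation}\label{eq:chain}
A_{k-1}\le C_1A_k+|H_k|
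\end{equation}
for some constant $C_1\ge1$.

Fix a frequency $h$. We claim that the nodes $\tau$ for which $h$ lies in the spectrum of some $v_\tau\overline{v_{\tau'}}$ form a slice. Write $h=\zeta-\zeta'$ with $\zeta,\zeta'$ in the two cells. By (iii) and \eqref{eq:nest}, both $\ell_\tau(\zeta')-\ell_\tau(\zeta)$ and $\ell_{\tau'}(\zeta)-\ell_{\tau'}(\zeta')$ lie in $[1,CT]$. So a positive combination $\ell\ge\ell_\tau$ of the two functions is constant along $h$, and $\ell(\xi_\tau)\lesssim T^2$. A center whose projection shares a $\frac12$-cell with that of $\xi_\tau$ therefore has $\ell_\tau\lesssim T^2$. There are $O(T^{2n})$ such centers, which proves the claim.

Plancherel's theorem and \eqref{eq:sigma} now give
\begin{equation}\label{eq:high}
\|H_k\|_2^2\lessapprox\frac Nb\sum_\tau\big\||v_\tau|^2*\varpi_\tau\big\|_2^2\lesssim\frac{N^2}{b}\sigma a^2V .
\end{equation}

\textbf{Step 3: conclusion.} We may assume that on $\Omega$ the function $A_j$ of the $i$-th family has a fixed size $A^i$. Choose $i$ maximizing $A^i/\lambda_i^2$, and drop this index. By (iii) the spectra at level $j$ are $1/r$-separated, so $P_r|\sum v_\tau|^2\lesssim A_j$. Lemma \ref{le:LW} shows that
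\begin{equation}\label{eq:dens}
\Omega\text{ has density }\lessapprox(A/\lambda^2)^{n/d}\text{ in every ball of radius }r .
\end{equation}

Suppose first that $A_I\gtrsim A$ on half of $\Omega$. Since $\lambda^2\lessapprox r^nA$ and $\|A_I\|_{p/2}\lesssim1$, we get $\lambda|\Omega|^{1/p}\lessapprox r^{n/2}\lessapprox R^{\beta/4}$. This is the required gain.

Otherwise we may assume that the first index $k>j$ with $A_k\le(2C_1)^{j-k}A_j$ exists and is constant on $\Omega$. By \eqref{eq:chain}, $|H_k|\gtrsim A$ on $\Omega$. Since $H_k$ has spectrum in $B(0,1/r)$, the $r$-neighborhood of $\Omega$ has measure $\lesssim A^{-2}\|H_k\|_2^2$. Write $A=\delta\sigma N$. Then \eqref{eq:high}, \eqref{eq:dens} and $\sigma\lesssim a^2$ give
\[
t^{q_0}z\lessapprox\max(1,\delta^{-1})\,b^{-1}.
\]
Multiply this by the square of \eqref{eq:slices}. The definition of $p_n$ yields $t^pz\lessapprox\max(1,\delta^{-1})$.

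On the other hand, apply Lemma \ref{le:tree}(a) at level $k$ with leaf weights $\min(1,\rho_\tau/\sigma)$. Their sum is $\lesssim\delta N$ on $\Omega$, so $t^pz\lessapprox T^{kp\beta}\delta^{p/2-1}$. For every $\delta$ the two bounds imply $t^pz\lessapprox T^{2k\beta}$. By \eqref{eq:Z},
\[
\lambda|\Omega|^{1/p}=Z\,t\,z^{1/p}\lessapprox R^\beta r^{-\beta(1-2/p)} .
\]
Taking $I$ large proves the claim, and the theorem. \qed

\section{Removing the dependence on the diameter}\label{sec:gaps}

From now on $n\in\{3,4,5\}$ and $\Delta$ is a large parameter. A quantity is \emph{polynomial} if it lies between $\Delta^{-A}$ and $\Delta^A$, where $A$ is fixed but arbitrary. We write $X\lessapprox Y$ if $X\le C_{\eps,A}\Delta^\eps Y$ for every $\eps>0$. We take $Q$ to be a sufficiently small power of $\Delta$, so that factors $Q^C$ are absorbed. The exponents $c$ and $C$ do not depend on $A$.

In this section $F\subset\partial K$ lies in at most $\Delta$ unit cubes and satisfies
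\begin{equation}\label{eq:robust}
\nu(\xi)\cdot(\xi-\xi')\ge|\xi-\xi'|/\Delta\qquad\text{for }\xi,\xi'\in F,\ |\xi-\xi'|\ge\Delta .
\end{equation}
Its diameter is arbitrary. Put $\Gamma=\Delta^{100n}$.

\begin{lemma}\label{le:ramsey}
Given $k$, the set $F$ splits into $O(\Delta^{1/k})$ sets with the following structure. There are scales $t_l=t_0\Gamma^{kl}$, with $\Gamma\le t_0\le\Gamma^k$, and nested partitions into \emph{clusters} of levels $l=0,1,\dots$. The clusters of level $l$ have diameter at most $t_l\Gamma^{-3/4}$ and are $t_l$-separated.
\end{lemma}

\begin{proof}
At stage $i$, join cubes at distance at most $\Gamma^i$. The components have diameter $\lesssim\Delta\Gamma^i$. Fix a residue modulo $k$. Call a set of cubes admissible if, at each stage $i\ge1$ with this residue, it meets only one stage $i-1$ component inside each stage $i$ component. Admissible sets have the required structure.

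For a component $v$, let $s_1(v),\dots,s_k(v)$ be the largest sizes of admissible subsets for the $k$ residues. When we move up one stage, one of these numbers is a maximum over the children and the others are sums. H\"older's inequality gives $\prod s_i(v)\ge(\#v)^{k-1}$ by induction. Now remove largest admissible sets one after another.
\end{proof}

Assume that $F$ has this structure. For a cluster $v$ of level $l$, pick $\xi_v\in v$ and put $B_v=B(\xi_v,t_l\Gamma^{-1/2})$. We do not distinguish $B_v$ from its bounded dilates.

\begin{lemma}\label{le:slow}
Let $Z$ be a set of disjoint clusters. Suppose that in the tree they span, every node has at most $b$ children and every path has at most $b$ branching nodes. If $U_z$ has spectrum in $B_z$ and $2\le p\le4$, then
\[
\Big\|\sum U_z\Big\|_p\lesssim b^C\Big(\sum\|U_z\|_p^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
By interpolation we may take $p=4$. Let $D$ be the best constant over all subsets of $Z$. For $X\subset Z$ write $U_X=\sum_{z\in X}U_z$ and $a(X)=\sum_{z\in X}\|U_z\|_4^2$, normalized so that $a(Z)=1$. Let $\nu_z=\nu(\xi_z)$. The \emph{walls} of a node are the hyperplanes $(\xi_{w_1}-\xi_{w_2})^\perp$, where $w_1\ne w_2$ are its children.

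We expand $U_Z^2$ by a branching procedure. A state is a pair $(X,v')$, where $X\subset Z$ lies in a node $v$ of the same level as the node $v'$. We start from $Z$ and the root, and stop when $v$ or $v'$ belongs to $Z$. Otherwise, split $X$ into sets $X_\sigma$ according to the position $\sigma$ of $\nu_z$ relative to the walls of $v'$. Then pass to all states $(X_\sigma\cap w,w')$, where $w$ and $w'$ are children of $v$ and $v'$. Let $\pi(X,v')$ be the product of the ratios $a(X_\sigma)/a(X)$ met on the way. Then $U_Z^2=\sum U_XU_{v'}$, summed over the terminal states.

Fix a frequency $\zeta$, a state and a position $\sigma$. At most one successor has $\zeta\in B_w+B_{w'}$. Indeed, two such successors would have $w_1\neq w_2$, $w'_1\neq w'_2$ and
\[
\xi_{w_1}-\xi_{w_2}=\xi_{w'_2}-\xi_{w'_1}+O(t_l\Gamma^{-1/2}).
\]
By \eqref{eq:robust}, a wall of $v'$ would then strictly separate the normals of $w_1$ from those of $w_2$. So $\sum\pi\le1$ over the terminal states whose spectrum contains $\zeta$.

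In a terminal state one factor is a single $U_z$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
\[
\|U_Z\|_4^4\le\sum\frac{\|U_X\|_4^2\|U_{v'}\|_4^2}{\pi(X,v')}\le D^2\sum_{z'\in Z}a(z')\sum_{(X,v'):\,z'\subset v'}\frac{a(X)}{\pi(X,v')} .
\]
Here $a(X)/\pi$ is the product of the ratios $a(X_\sigma\cap w)/a(X_\sigma)$. Fix $z'$. Its ancestors have at most $b^3$ walls in total, and these cut out $O(b^{3n})$ faces. A face determines every $\sigma$, and for a given face the products sum to at most $1$. Hence $D^4\lesssim D^2b^{3n}$.
\end{proof}

Let $z(\xi)$ be the cluster of level $0$ containing $\xi$. Let $\psi$ be a Schwartz function with spectrum in $B(0,t_0\Gamma^{-1/2})$. For $g\in L^1(\mu)$ and $G\subset F$ put
\[
U_G(y)=\psi(y)\int_Ge^{iy\cdot\xi_{z(\xi)}}g(\xi)\,d\mu(\xi).
\]

\begin{proposition}\label{prop:free}
Let $z$ range over the clusters of level $0$. Then
\begin{equation}\label{eq:free1}
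\|U_F\|_{p_n}^2\lessapprox\sum\|U_z\|_{p_n}^2,
\end{equation}
and
\begin{equation}\label{eq:free2}
\|U_F\|_q^2\lessapprox\sum\|U_z\|_q^2+\sum_\tau\sum_{(G_i)}\prod_{i=1}^n\|U_{G_i}\|_q^{2/n}.
\end{equation}
The sets $\tau\subset F$ have bounded overlap. Each carries a frame of polynomial eccentricity, and $\lessapprox1$ tuples of subsets $G_i\subset\tau$ whose normals lie in transversal caps in that frame. None of these objects depends on $g$.
\end{proposition}

\begin{proof}
First consider the children of a single cluster $v$ of level $l$. Rescale $K\cap B_v$ to unit size, and let $1/R$ be a large multiple of the rescaled radius of the children's balls. Then $R$ is polynomial. The contribution of $\xi\in w$, where $w$ is a child, is an atom with position $\xi_w$ and normal $\nu(\xi)$. By \eqref{eq:robust}, different positions lie in different cells. So any subset of the children decouples in $L^{p_n}$ by Theorem \ref{thm:dec}. In $L^q$ it decouples up to broad terms, by \eqref{eq:BG}, \eqref{eq:exps} and \eqref{eq:peetre}. It remains to combine these steps without a loss at every level.

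Fix a large integer $m$. Give a cluster that contains $N$ clusters of level $0$ the rank $\lfloor m\log_\Delta N\rfloor$. Mark the root, and every cluster whose rank is lower than that of its parent. At a constant cost, keep only those $z$ whose ancestors have a prescribed set of ranks. The gaps $g_i$ between consecutive ranks have sum at most $m$. Across a gap $g_i$, a marked cluster has at most $\Delta^{2g_i/m}$ marked successors.

The harmonic series shows that for some $I\le\sqrt m$, all but the $I$ largest gaps are $\lesssim m/((I+1)\log m)$. The small gaps form at most $I+1$ runs. Lemma \ref{le:slow} treats each run, with a total loss $\Delta^{C/\log m}$.

Consider a large gap below a marked cluster $v$. The descendants of $v$ of the same rank form a union of at most $\Delta^{1/m}$ chains, and we treat each chain separately. The successors attached to the different members of a chain, other than the last, lie in disjoint annuli about a point of the last member. The radii are separated by large factors. The Littlewood--Paley inequality decouples these annuli, and the first paragraph applies inside each one.

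Finally, a cluster of rank $0$ is split by the triangle inequality. The total loss is $\Delta^{C/\log m}$, and $m$ is arbitrary.
\end{proof}

\section{Localized restriction estimates}\label{sec:loc}

\begin{lemma}\label{le:sparse}
Let $f$ be supported in a ball of radius $\rho\ge1$, and let $r\ge1$. Let $x_1,\dots,x_N$ be $(Nr\rho/\alpha)^C$-separated. Suppose that the normals on $\operatorname{supp}f$ make an angle at least $\alpha$ with every line $\R(x_i-x_j)$. Then
\[
\sum_jr^dP_r|u|^2(x_j)\lesssim\int|f|^2|\omega|^{-1}d\mu .
\]
\end{lemma}

\begin{proof}
The kernel of $P_r$ is dominated by an average of translated balls. So by duality it suffices to show
\[
\int\chi\,\Big|\sum\widehat{G_j}\Big|^2dS\lesssim r\sum\|G_j\|_2^2\qquad\text{for }\operatorname{supp}G_j\subset B(x_j,r).
\]
Here $\chi$ is a smooth cutoff in $\xi$ times a smooth cutoff in $\nu(\xi)$, equal to $1$ on $\operatorname{supp}f$. The diagonal terms are bounded by \eqref{eq:trace}. For the other terms, integrate by parts once on $\partial K$. By convexity the mean curvature has integral $O(\rho^d)$ over the ball. Hence $|\widehat{\chi dS}(x)|\lesssim\alpha^{-2}\rho^d/|x|$ at the relevant points $x$, which suffices.
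\end{proof}

\begin{lemma}\label{le:multi}
For $1\le i\le n$, let $f_i$ be supported where the normal lies in the $i$-th of $n$ transversal caps, and where $|\omega|\ge\omega_i$. Suppose that $\omega_i$ and $|\omega|$ are polynomial there. Split $f_i$ into disjointly supported pieces of polynomial diameter. Let $S_i$ be the square function of their extensions. Suppose $S_i\le\Sigma_i$, with $\Sigma_i/\|f_i\|$ polynomial. Then for $t>2/d$,
\[
\int\prod S_i^t\lessapprox\prod\big(\omega_i^{-1}\|f_i\|^2\big)^{1/d}\,\Sigma_i^{t-2/d}.
\]
\end{lemma}

\begin{proof}
Let $\|f_i\|=1$ and $X=\{S_i\ge\lambda_i\text{ for all }i\}$. It suffices to bound $|X|$ by $\prod(\omega_i\lambda_i^2)^{-1/d}$, with an arbitrarily small power loss in $\Delta_1=\Delta+\max\lambda_i^{-1}$. Enlarging $\Delta$, we may assume that all the data lie between $1/\Delta$ and $\Delta$.

Given $N$ points, delete from $f_i$ the normals within $\alpha$ of their differences. By \eqref{eq:cone}, this changes $S_i$ by less than $\lambda_i/2$ if $\alpha=(N\Delta_1)^{-C}$. So Lemma \ref{le:sparse} is available for each piece.

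With $r=1$, that lemma shows that $X$ contains at most $\Delta_1^C$ points that are $\Delta_1^{C'}$-separated. So $X$ is covered by $\Delta_1^{C}$ unit balls. By Lemma \ref{le:cover} with $k$ large, we may restrict to one collection of balls $B(x_j,r)$ with $r\le\Delta_1^{O_k(1)}$, to which Lemma \ref{le:sparse} applies. The spectrum of $S_i^2$ lies in $\{|k\cdot e_i|\le Q^{-3n}|k|\}$. Up to acceptable losses, Lemma \ref{le:LW} gives
\[
|X|\prod\lambda_i^{2/d}\lesssim\sum_j\prod_i\big(r^dP_rS_i^2(x_j)\big)^{1/d}\lesssim\prod\omega_i^{-1/d}.\qedhere
\]
\end{proof}

If $|\omega|\sim\omega_i$ on $\operatorname{supp}f_i$, then \eqref{eq:cone} allows us to take $\Sigma_i=C\omega_i^{n/2}\|f_i\|$. Since $q/n-2/d=2/(nd)$, the powers of $\omega_i$ cancel exactly at $t=q/n$. So, for $f_i$ of polynomial diameter,
\begin{equation}\label{eq:broadq}
\Big\|\prod|u_i|^{1/n}\Big\|_q\lessapprox\prod\|f_i\|^{1/n}.
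\end{equation}
The next proposition says that this is far from sharp when the surface has gaps.

\begin{proposition}\label{prop:gap}
There is $C_0=C_0(n)$ such that the following holds for every $A$ and all $\gamma<\gamma_0(A)$. Let $F$ lie in a ball of radius $\gamma^{-A}$, with $\gamma\le|\omega|\le\gamma^{-1}$ on $F$. Suppose that $\mu(F\cap B)\le\gamma^{C_0}$ for every unit ball $B$. If $|f|\le1_F$, then $|\{|u|\ge\gamma\}|\le\gamma$.
\end{proposition}

\begin{proof}
Write $X\preceq Y$ for $X\le\gamma^{-C}Y$, and $X\asymp Y$ for the two-sided bound. These exponents, and the terms $O(1)$ below, depend only on $n$. We may assume that $1/\gamma$ is a power of two. Suppose that $|u|\ge\gamma$ on a set $\Omega$ of measure $\gamma$.

Let $m$ be a large even integer, and partition the sphere into caps $e$ of diameter $\gamma^m$. A \emph{$j$-cube} is a dyadic cube of side $\gamma^j$ in frequency space. A \emph{$j$-piece} is the part of a $j$-cube on which the normal lies in one cap. A \emph{$j$-box} is a dyadic cube of side $\gamma^{-j}$ in physical space. We only use $|j|\le C(A+m)$.

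Sort the points of $F$ by the dyadic sizes of the measures of $F$ in their $j$-cubes and $j$-pieces. Keep one class, on which these sizes are $\gamma^{a(j)}$ and $\gamma^{\tilde a(j)}$. We still have $|u|\succeq1$ on $\Omega$ and $|\Omega|\succeq1$, so the class has measure $\asymp1$. It therefore meets $\asymp\gamma^{-a(j)}$ cubes and $\asymp\gamma^{-\tilde a(j)}$ pieces. Put
\[
D(j)=dj-a(j),\qquad E(j)=\tilde a(j)-a(j),\qquad a_0=a(0)\ge C_0-O(1).
\]
Up to errors $O(1)$ we have the following facts.
\begin{itemize}
\item $D$ is nondecreasing.
\item $E$ is nonincreasing, with values in $[0,dm]$.
\item $0\le\tilde a(j')-\tilde a(j)\le n(j'-j)$ for $j'\ge j$.
\end{itemize}
The first holds because the surface is convex. The second holds because a $j$-cube meets at most $2\gamma^{-E(j)}$ caps. The third follows by counting subcubes. Moreover,
\begin{equation}\label{eq:minty}
E(j+m)\le D(j+m)-D(j)+O(1).
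\end{equation}
Indeed, rescale a $j$-cube to unit size. The map $\xi\mapsto\xi+\nu(\xi)$ sends $\partial K$ onto a convex surface, and $\xi,\nu$ are Lipschitz functions of the image. So the cube contains $O(\gamma^{-dm})$ pieces of level $j+m$.

\textbf{Step 1.} Let $\Omega_j$ be the union of the $j$-boxes that meet $\Omega$. We claim that
\begin{equation}\label{eq:Omj}
|\Omega_j|\asymp\gamma^{-na(j)/d}.
\end{equation}
Take $Q=\gamma^{-C}$. The normals within $1/Q$ of a hyperplane carry negligible measure. So at each point of $\Omega$ there are $n$ transversal caps whose contributions are all $\succeq1$.

By local orthogonality and Lemma \ref{le:LW}, $\Omega$ has density $\preceq\gamma^{na(j)/d}$ in each $j$-box. This gives the lower bound.

For the upper bound, split the contribution of each cap by $j$-cubes and form $S_i$. Then $S_i^2\preceq\gamma^{a(j)}$ everywhere. By Cauchy--Schwarz, $S_i^2\succeq\gamma^{a(j)}$ at the point considered. By Bernstein's inequality, this persists on a ball of radius $\succeq\gamma^{-j}$. Now apply Lemma \ref{le:multi}.

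\textbf{Step 2.} Let $j^+$ be the first index with $\tilde a(j^+)\ge\tilde a(j)+C_1$, where $C_1=C_1(n)$ is large. Put $j'=j^++m$. We claim that
\begin{equation}\label{eq:window}
D(j')-D(j^+)\le n\big(E(j)-E(j')\big)+O(1).
\end{equation}
For a cap $e$, let $\rho_e=\sum|u_G|^2$, summed over its $j$-pieces $G$. Then $\rho_e\preceq\gamma^{\tilde a(j)+dm}$. As in Step 1, $\sum\rho_e\succeq\gamma^{\tilde a(j)}$ on a portion $\succeq1$ of each doubled box of $\Omega_j$. By local orthogonality,
\[
P_{\gamma^{-l}}\rho_e\preceq\gamma^{\tilde a(l)+dm}\qquad\text{for }l\ge j .
\]
Taking $l=j^+$ shows that the frequencies below $\gamma^{j^+}$ contribute negligibly to $\sum\rho_e$.

The remaining part of $\rho_e$ has spectrum in $\{|k|\ge\gamma^{j^+},\ |k\cdot e|\le\gamma^m|k|\}$. These sets overlap $O(\gamma^{-(d-1)m})$ times, even after thickening by $\gamma^{j'}$. So on a $j'$-box, the sum of the remaining parts has mean square $\preceq\gamma^{m+\tilde a(j)+\tilde a(j')}$. Hence $\Omega_j$ has density $\preceq\gamma^{m+\tilde a(j')-\tilde a(j)}$ in that box. Comparing with \eqref{eq:Omj},
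\[
a(j')-a(j)\ge dm-d\big(E(j)-E(j')\big)-O(1).
\]
Since $a(j^+)-a(j)\le E(j)-E(j')+O(1)$, this gives \eqref{eq:window}.

\textbf{Step 3.} Let $\zeta>0$ be small. Start at $j_0=-A-1$, where $\tilde a\le dm+O(1)$, and put $j_{i+1}=j_i^++m$. Each step raises $\tilde a$ by at most $nm+O(1)$. So if $C_0\gg m/\zeta$, the first $1/\zeta$ steps stay below $0$.

In one of these steps $E$ drops by $O(\zeta m)$, provided $m\ge1/\zeta$. By \eqref{eq:window}, $D$ increases by $O(\zeta m)$ on $[j_i^+,j_i^++m]$. By \eqref{eq:minty}, $E=O(\zeta m)$ at $j_{i+1}$. Hence $E=O(\zeta m)$ at $j_i$ and at all later indices.

Suppose $D$ increases by $O(\zeta m)$ on a window $[l,l+m]$ with $l\ge j_i$. Then $\tilde a$ increases by more than $C_1$ on the second half of the window. So $(l+m/2)^+$ lies in that half, and by \eqref{eq:window} it starts another such window. Consequently
\[
D(J)\le D(0)+O(\zeta(J+m))=-a_0+O(\zeta(J+m))\qquad\text{for }J\ge0 .
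\]

\textbf{Step 4.} Take $J=\lceil C_2a_0\rceil$ with $C_2=C_2(n)$ large, and then take $\zeta\ll1/C_2$. By \eqref{eq:Omj}, $\Omega_J$ consists of $\asymp\gamma^{nD(J)/d}$ boxes. So $\Omega$ contains $N\sim\gamma^{-(1+1/2d)a_0}$ points $x_j$ that are $\gamma^{-J}$-separated.

Delete the normals within $(\gamma/N)^C$ of their differences. This changes $u$ negligibly. Apply Lemma \ref{le:sparse} to each unit cube $G$:
\[
N\preceq\sum_j|u(x_j)|^2\preceq\gamma^{-a_0}\sum_G\sum_j|u_G(x_j)|^2\preceq\gamma^{-a_0}.
\]
This is false when $C_0$ is large.
\end{proof}

Fix a compact part of $\partial K$, in which all functions $f$ will be supported. Let $\A\ge1$ be the least number such that
\[
\int_\Omega|\E f|\le\A|\Omega|^{1/q'}\|f\|\qquad\text{for all }\Omega,f .
\]
It is finite by the classical Stein--Tomas theorem, and it is affine invariant. Put $\eta(\Omega)=\sup|\Omega\cap B|$, the supremum being over the ellipsoids of volume one.

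\begin{proposition}\label{prop:poly}
Let $\operatorname{supp}f$ have polynomial diameter, with $|\omega|$ polynomial on it. Let $|\Omega|\le1$ and $\eta(\Omega)\le\eta$, with $\eta\le1$ polynomial. Then
\[
\|u\|_{L^2(\Omega)}\lessapprox\A\eta^c\|f\| .
\]
\end{proposition}

\begin{proof}
We first treat transversal pieces with $\|f_i\|\le1$, and show that
\begin{equation}\label{eq:broadgain}
\int_\Omega\prod|u_i|^{1/n}\lessapprox\A\eta^c .
\end{equation}
We may assume that $|\omega|\sim\omega_i$ on $\operatorname{supp}f_i$. Suppose that the left side exceeds $\gamma\A$, where $\gamma=\min(\eta^c,\Delta^{-\eps})$. We prove that $\eta\ge\gamma^C$. For small $c$ this forces $\eta\ge\Delta^{-C\eps}$, and then \eqref{eq:broadq} already gives \eqref{eq:broadgain}.

Use $\preceq$ as before. By \eqref{eq:broadq} we have $\A\preceq1$, and the product is $\succeq1$ on a subset of $\Omega$ of measure $\succeq1$. By the definition of $\A$, we can shrink this subset so that $|u_i|\asymp1$ on it for all $i$. Since $|u_i|\lesssim\omega_i^{n/2}$, we get $\omega_i\succeq1$. Lemma \ref{le:multi} with $2/d<t<q/n$ gives $\prod\omega_i\preceq1$. So $\omega_1\asymp1$.

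The part of $f_1$ where $|f_1|\ge\gamma^{-C}$ has negligible $L^1$ norm. By Proposition \ref{prop:gap}, the unit cubes in which $\operatorname{supp}f_1$ has measure at most $\gamma^{C'}$ are negligible too. There are $\preceq1$ other cubes. So for one cube $G$, the function $u_{1,G}$ is $\succeq1$ on a subset of $\Omega$ of measure $\succeq1$. Its modulus has Lipschitz constant $\preceq1$. By the definition of $\A$, that level set is covered by $\preceq1$ unit balls. Hence $\eta\succeq1$, which proves \eqref{eq:broadgain}.

Now let $\|f\|=1$. Fix $p$ with $q<p\le\min(p_{n-1},2q-2)$, which is possible by \eqref{eq:exps}. Put $a=(p-q)/(p/2-1)\le1$. Regard $u$ as an integral of atoms and build the tree, with $R$ polynomial. By \eqref{eq:cone}, we can take $R$ so large that the leaves have measure at most any prescribed power of $1/\Delta$. All frames have polynomial eccentricity.

Put $b_\tau=\Br_\tau/\|f_\tau\|$. Use the weights $w_\tau=\|f_\tau\|^2b_\tau^a$ at internal nodes and $w_\tau=\eta\|f_\tau\|^2$ at leaves. By \eqref{eq:broadq}, \eqref{eq:broadgain} and \eqref{eq:peetre},
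\[
\|b_\tau\|_q\lessapprox1,\qquad \int_\Omega b_\tau\lessapprox\A\eta^c .
\]
At a leaf, $\|u_\tau\|_p^p\lesssim\A^q\mu(\tau)^{(p-q)/2}\|f_\tau\|^p$. Since $p-a(p/2-1)=q$, Lemma \ref{le:tree}(b) gives
\[
\int|u|^pW^{1-p/2}\lessapprox\A^q .
\]
Also $\int_\Omega W\lessapprox(\A\eta^c)^a$. By H\"older's inequality,
\[
\int_\Omega|u|^2\lessapprox\A^{2q/p}(\A\eta^c)^{a(1-2/p)}=\A^2\eta^{c'}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We will use the following greedy decomposition. Let $|\Omega|\le1$ and $\eta>0$. After removing from $\Omega$ at most $1/\eta$ ellipsoids of volume one, we are left with a set $\Omega_0$ such that $\eta(\Omega_0)\le\eta$.

\begin{proposition}\label{prop:nodiam}
Let $|\Omega|\le1$ and $\eta(\Omega)\le\eta$, with $\eta\le1$ polynomial. Suppose that $\Omega$ is covered by polynomially many unit balls, and that $|\omega|$ has a polynomial upper bound on $\operatorname{supp}f$. Then
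\[
\int_\Omega|u|\lessapprox\A\eta^c\|f\| .
\]
\end{proposition}

\begin{proof}
Let $\|f\|=1$, and let $X$ be the union of the doubled balls.

\textbf{Step 1: reductions.} By \eqref{eq:cone}, $\operatorname{supp}f$ has polynomially bounded measure. We discard three parts of it, each negligible on $X$ when the threshold is a large enough power of $1/\Delta$.
\begin{itemize}
\item The set where $|\omega|$ is very small. Here we use \eqref{eq:cone}.
\item The unit cubes of very small measure. Here we use local orthogonality. Polynomially many cubes remain.
\item The normals that are nearly orthogonal to the difference of two centers of the remaining cubes. Here we use \eqref{eq:cone} again.
\end{itemize}
After enlarging $\Delta$, the remaining set $F$ satisfies \eqref{eq:robust}, and all the data are bounded by $\Delta$. By Lemma \ref{le:ramsey} with $k$ large, we may assume that $F$ has the cluster structure.

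Let $\gamma$ be a small fixed power of $\eta$. At most $\gamma^{-2}$ clusters $z$ of level $0$ have $\|f_z\|\ge\gamma$, and Proposition \ref{prop:poly} handles each of them. So we may assume that $\|f_z\|\le\gamma$ for all $z$. We will prove that
\begin{equation}\label{eq:light}
\|u\|_{L^q(\Omega)}\lessapprox\A\gamma^c .
\end{equation}

\textbf{Step 2: square functions.} Let $\mathcal G$ be a family of subsets of clusters of level $0$, with overlap $\lessapprox1$. Put $S^2=\sum_{G\in\mathcal G}|u_G|^2$. We claim that
\begin{equation}\label{eq:square}
\|S\|_{L^q(X)}\lessapprox\A\gamma^c .
\end{equation}
Only polynomial levels of $S$ matter. After a dilation, it suffices to bound $\|S\|_{L^2(\Omega')}$ when $|\Omega'|=1$.

Apply the greedy decomposition to $\Omega'$, with a small power $\eta_1$ of $\gamma$. On the remainder, Proposition \ref{prop:poly} gives the bound $\A\eta_1^c$. On an ellipsoid $x+B$, split $f$ according to whether $\omega\in\Lambda B$. By \eqref{eq:cone} and \eqref{eq:box},
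\[
\int_{x+B}S^2\lessapprox\Lambda^n\gamma^2+\Lambda^{-1}.
\]
Taking $\Lambda=\gamma^{-1/n}$ proves \eqref{eq:square}.

\textbf{Step 3: the gaps.} Put $\rho=\Gamma^{1/2}/t_0$. For each $x$, apply Proposition \ref{prop:free} to $g(\xi)=e^{ix\cdot\xi}f(\xi)$, with $|\psi|\ge1$ on $B(0,\rho)$ and with the measure $\rho^{-n}dy$. For $|y|\le\rho$, the function $U_F/\psi$ differs from $u(x+y)$ by at most $\Gamma^{-1/4}\|f\|_{L^1(\mu)}$. This is negligible.

We may split the sets $G_i$ so that $|\omega|\sim\omega_i$ on them, in the frame of $\tau$ normalized to have determinant one. Put
\[
S_i(x)^2=\sum_z|u_{G_i\cap z}(x)|^2,\qquad \Sigma_i=C\omega_i^{n/2}\|f_\tau\| .
\]
Then $\|U_{G_i}\|_\infty\lesssim\Sigma_i$, and $\|U_{G_i}\|_{p_n}\lessapprox S_i(x)$ by \eqref{eq:free1}. Therefore
\[
\prod\|U_{G_i}\|_q^{1/n}\lessapprox\mathcal B_\vartheta(x):=\prod\big(S_i^\vartheta\Sigma_i^{1-\vartheta}\big)^{1/n}\qquad\text{with }\vartheta=p_n/q .
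\]
Since $p_n>q_0$, we can pick $\vartheta_0$ with $q_0/q<\vartheta_0<\vartheta$. Lemma \ref{le:multi} gives $\|\mathcal B_{\vartheta_0}\|_q\lessapprox\|f_\tau\|$, by the same cancellation as in \eqref{eq:broadq}. Summing over all $\tau$ and all tuples,
\[
\Big\|\Big(\sum\mathcal B_{\vartheta_0}^2\Big)^{1/2}\Big\|_q\lessapprox1 .
\]
On the other hand, $\sum\mathcal B_1^2$ is dominated by a function $S^2$ as in Step 2. So is the first sum in \eqref{eq:free2}. Now $\mathcal B_\vartheta$ is a weighted geometric mean of $\mathcal B_{\vartheta_0}$ and $\mathcal B_1$. Take the $L^q(X)$ norm in $x$ of the square root of \eqref{eq:free2}. H\"older's inequality and \eqref{eq:square} give \eqref{eq:light}.
\end{proof}

\begin{proposition}\label{prop:key}
We have $\A\le C$. Moreover, whenever $|\Omega|\le1$,
\begin{equation}\label{eq:key}
\int_\Omega|\E f|\le C\,\eta(\Omega)^c\|f\| .
\end{equation}
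\end{proposition}

\begin{proof}
We first prove \eqref{eq:key} with an extra factor $\A$. Let $\|f\|=1$. Exhaust $\Omega$ greedily by ellipsoids of volume one, and group the pieces by their dyadic measure $\eta$. The bounds will be summable in $\eta$. So we may assume that $\eta(\Omega)\lesssim\eta$, and that $\Omega$ is a disjoint union of $O(1/\eta)$ sets $\Omega_i\subset x_i+B_i$. Here the $B_i$ are centered ellipsoids of volume one.

Define the distance between $B_i$ and $B_j$ as the least $\log\lambda$ such that each lies in $\lambda$ times the other. Put
\[
\Lambda=\eta^{-10},\qquad F_i=\{\omega\in\Lambda B_i\}.
\]
If $B_i$ and $B_j$ are at distance at least $D$, then $\mu(F_i\cap F_j)\lesssim\Lambda^ne^{-D}$ by \eqref{eq:cone}. Take $D=C\log(1/\eta)$ and apply Lemma \ref{le:cover} with $r_i=10^iD$. At a cost $\eta^{-2/k}$, we may assume that the indices fall into $D$-separated groups $\alpha$, each of radius $O_k(D)$.

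Let $\Omega_\alpha=\bigcup_{i\in\alpha}\Omega_i$. Let $f_\alpha$ be the restriction of $f$ to the points that lie in some $F_i$ with $i\in\alpha$, and in no $F_j$ with $j\notin\alpha$. By \eqref{eq:box}, replacing $f$ by $f_\alpha$ on each $\Omega_\alpha$ causes a total error $O(\eta)$.

In suitable coordinates, Proposition \ref{prop:nodiam} applies to $f_\alpha$ and $\Omega_\alpha$ with $\Delta=1/\eta$. We take a geometric mean of its conclusion and the definition of $\A$, using $1/q'>1/2$:
\[
\int_{\Omega_\alpha}|\E f_\alpha|\lesssim\A\eta^c|\Omega_\alpha|^{1/2}\|f_\alpha\| .
\]
The exponent $c$ does not depend on $k$. Sum over $\alpha$ by Cauchy--Schwarz, and fix $k>4/c$. This proves \eqref{eq:key} with the factor $\A$.

By \eqref{eq:cone} and \eqref{eq:box}, $\int_B|u|\lesssim\|f\|$ for every ellipsoid $B$ of volume one. The greedy decomposition and scaling then give $\A\le C\eta^{-1}+C\A\eta^c$ for every $\eta\in(0,1)$. Since $\A$ is finite, $\A\le C$.
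\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $\phi$ is smooth with positive definite Hessian. Let $|f|\le1_F$, $\mu(F)=m$ and $|\Omega|=1$. If $m\le1$, then $\int_\Omega|u|\le m$. If $m\ge1$, then \eqref{eq:cone}, \eqref{eq:box}, \eqref{eq:key} and the greedy decomposition give
\[
\int_\Omega|u|\lesssim\eta^cm^{1/2}+\eta^{-1}\big(\Lambda^n+\Lambda^{-1/2}m^{1/2}\big).
\]
Take $\Lambda=m^{1/4n}$ and $\eta=\Lambda^{-1/4}$. In both cases $\int_\Omega|u|\lesssim m^{1/p_*}$, for some $p_*\in(2,q_0)$.

By scaling, $\E$ is of restricted weak type $(p_*,\frac{d+2}dp_*')$. It also maps $L^1$ to $L^\infty$. The Marcinkiewicz theorem shows that $\E$ maps $L^p$ to $L^{s,p}\subset L^s$ for $1<p<p_*$.

Now let $\phi$ be any convex function. Near a compact subset of $U$, it agrees with a Lipschitz convex function on $\R^d$. Mollify this function and add $\eps|\xi|^2$. The approximations converge locally uniformly, and their Hessians converge to $D^2\phi$ almost everywhere. Fatou's lemma, applied to the dual inequality $\|\widehat G\|_{L^{p'}(\mu)}\le C\|G\|_{s'}$, completes the proof.
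\end{proof}

\section{The refinement of the Strichartz inequality}\label{sec:ref}

\begin{proof}[Proof of Theorem \ref{thm:refined}]
The dual form of \eqref{eq:key} states that $\|\widehat G\|_{L^2(\mu)}\le C\eta(\Omega)^c$ when $|G|\le1_\Omega$ and $|\Omega|\le1$. So by Fatou's lemma, \eqref{eq:key} holds for every convex $\phi$.

Let $\|f\|=1$, and let $\mathcal X$ be the supremum in the theorem. It is affine invariant, and we may assume that $\mathcal X\le1$. Let $B$ be an ellipsoid of volume one, which we may take to be a ball. Split $f$ into the parts where $|f|>\Lambda$, where $|f|<1/\Lambda$, and the rest.

The first two parts have norm at most $\Lambda^{-c}$ in $L^p(\mu)$, for some $p<2$ and some $p\in(2,p_*)$ respectively. Theorem \ref{thm:main} applies to both. The third part has $L^1(\mu)$ norm at most $\Lambda$. By local orthogonality over unit cubes, its extension has $L^2(B)$ norm $\lesssim(\Lambda\mathcal X)^{1/2}$. Choosing $\Lambda=\mathcal X^{-1/2}$, we obtain
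\[
\int_B|u|\lesssim\mathcal X^c .
\]

For $|\Omega|=1$, the greedy decomposition now gives $\int_\Omega|u|\lesssim\eta^c+\eta^{-1}\mathcal X^c$. Optimizing in $\eta$ and scaling, we get $\|u\|_{L^{q,\infty}}\lesssim\mathcal X^{c}$, with a smaller $c$. Real interpolation of Theorem \ref{thm:main} gives $\|u\|_{L^{q,2}}\lesssim1$. Therefore
\[
\|u\|_q\lesssim\|u\|_{L^{q,2}}^{2/q}\,\|u\|_{L^{q,\infty}}^{1-2/q}\lesssim\mathcal X^{c(1-2/q)} .\qedhere
\]
\end{proof}

\end{document}
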